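\documentclass[10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{crl}[thrm]{Corollary}
\newtheorem{lemma}[thrm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{rmk}[thrm]{Remark}
\numberwithin{equation}{section}

\newcommand{\nc}{\newcommand}
\nc{\C}{\mathbb{C}} \nc{\Z}{\mathbb{Z}} \nc{\R}{\mathbb{R}}
\nc{\mfg}{\mathfrak{g}} \nc{\mfk}{\mathfrak{k}} \nc{\mfh}{\mathfrak{h}}
\nc{\mft}{\mathfrak{t}} \nc{\mfn}{\mathfrak{n}} \nc{\mfp}{\mathfrak{p}}
\nc{\mfu}{\mathfrak{u}} \nc{\mfm}{\mathfrak{m}}
\nc{\mfso}{\mathfrak{so}} \nc{\mfsl}{\mathfrak{sl}}
\nc{\mcC}{\mathcal{C}} \nc{\mcD}{\mathcal{D}} \nc{\mcM}{\mathcal{M}}
\nc{\msA}{\mathsf{A}} \nc{\msM}{\mathsf{M}} \nc{\msN}{\mathsf{N}}
\nc{\mbP}{\mathbf{P}}
\nc{\al}{\alpha} \nc{\la}{\lambda} \nc{\ga}{\gamma} \nc{\eps}{\epsilon}
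\nc{\ot}{\otimes} \nc{\wh}{\widehat} \nc{\wt}{\widetilde} \nc{\ol}{\overline}
\nc{\lan}{\langle} \nc{\ran}{\rangle}
\DeclareMathOperator{\gr}{gr} \DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom} \DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End} \DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\conv}{conv} \DeclareMathOperator{\wgt}{wt}
\DeclareMathOperator{\re}{Re} \DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Ad}{Ad}

\title{Standard modules of twisted Yangians of all types:\\ characters and reciprocity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct standard modules for the twisted Yangian of an arbitrary symmetric pair $(\mfg,\mfk)$ with $\mfg$ simple, and prove a positive formula for their characters. There is one family of such modules, indexed by Drinfeld polynomials, for every finite-dimensional irreducible $\mfk$-module, including those of spinor type. We then show that the modules with finitely many $\mfk$-types have an affine highest weight structure and satisfy BGG reciprocity.
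\end{abstract}

\maketitle
\tableofcontents
\setlength{\parskip}{1ex}

\section{Introduction}

Drinfeld polynomials label the finite-dimensional irreducible modules of a Yangian or a quantum loop algebra. Much of what is known about the structure of these modules comes from a second family, the standard or Weyl modules \cite{CP2,Nak}. Their characters were determined in \cite{FL,Nao} and expressed as sums over paths in \cite{LNSSS}. They satisfy a form of BGG reciprocity: see \cite{CI} for current algebras, and \cite{Fu} for categories of modules over simply laced quantum loop algebras.

Less is known about twisted Yangians. These coideal subalgebras of Yangians were introduced in type A in \cite{Ol,MR} and in types B, C, D in \cite{GR}, and they exist for every symmetric pair \cite{DMS,BR,Lu}. Their finite-dimensional irreducible modules were classified in type A by Molev and Ragoucy (see \cite{Mo,MR}), and in types CI, DIII and BCD0 by Guay, Regelskis and Wendlandt \cite{GRW1}. In \cite{GRW2}, which is our starting point, the same three authors treated the pairs $(\mfso_N,\mfso_{N-2}\oplus\mfso_2)$ and $(\mfso_{2n+1},\mfso_{2n})$. They also observed that the other orthogonal pairs require the construction of certain modules of spinor type. Families of modules of geometric origin are available in special cases, for instance in \cite{SY}. To our knowledge, there has been no general theory of standard modules for twisted Yangians.

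This article provides such a theory for every symmetric pair $(\mfg,\mfk)$, whether classical or exceptional, inner or outer. To each dominant integral weight $\la$ of $\mfk$ we attach a module $M(\la)$, defined by a universal property. We prove that it is free of finite rank over a polynomial algebra, and we compute the character of its fibres (Theorem \ref{T:char}). We then prove that the projective modules of each truncated category are filtered by the $M(\la)$, with multiplicities given by the same characters (Theorem \ref{T:BGG}).

Section \ref{sec:prelim} contains the definitions. The main choice made there is that of an order on the irreducible $\mfk$-modules. One could fix a Borel subalgebra of $\mfg$ and use its highest weights, as in \cite{GRW1,GRW2}. However, the resulting universal modules behave irregularly already for twisted current algebras, where their endomorphism algebras lead to Stanley--Reisner rings \cite{CKO}. We order weights by their length instead. For a Borel subgroup of a reductive group, this idea goes back to van der Kallen \cite{vdK}.

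In Section \ref{sec:Iw} we study modules over the positive part of an affine Lie algebra whose weights lie in a ball with an arbitrary real centre. The freedom to move the centre is what allows spinor weights. The closest earlier work is that of Feigin, Khoroshkin, Makedonskyi and Orr \cite{FKMO}, who found a highest weight structure for Iwahori algebras of untwisted type; see also \cite{FKM} for parahoric subalgebras of $\mfg[z]$. The exact sequences \eqref{ses} are a version of the decomposition procedure for generalized Weyl modules from \cite{FM1,FM2,FMO}. The use of Demazure functors to prove vanishing of extensions follows \cite{vdK,ChK}. Since we need all affine types and all centres, we give independent proofs.

Section \ref{sec:quant} passes to twisted Yangians. The relations of a standard module of the twisted current algebra, and all their syzygies, lie in $\mfk$-types which do not occur in the module. We deduce in Proposition \ref{P:flat} that the module and its whole resolution deform. This produces modules without using any presentation of the twisted Yangian. The coideal property enters only in Proposition \ref{P:A}, where the parameters are identified with Drinfeld polynomials.

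The main theorems are proven in Section \ref{sec:main}. They also give a parametrization of the irreducible modules for all symmetric pairs (Corollary \ref{C:irr}), and the existence of spinor modules (Remark \ref{R:ex}).

We do not determine when a finite-dimensional standard module is irreducible, nor its composition multiplicities. Corollary \ref{C:Euler} reduces the character of an irreducible module to finitely many extension groups. Computing these is the Kazhdan--Lusztig problem for twisted Yangians, and it is not solved here.

\section{Preliminaries}\label{sec:prelim}

Let $\mfg$ be a complex simple Lie algebra and $\theta$ an automorphism with $\theta^2=1$. We allow $\theta=1$. Let $\mfg=\mfk\oplus\mfm$ be the decomposition into eigenspaces, where $\mfk=\mfg^\theta$. The twisted current algebra is
\[
\mfp=\mfk[z^2]\oplus z\,\mfm[z^2]=\mfk\oplus\mfu ,
\]
where $\mfu$ is the part of positive degree in $z$. Fix a triangular decomposition $\mfk=\mfn_\mfk^-\oplus\mft\oplus\mfn_\mfk^+$. The centralizer $\mfh$ of $\mft$ in $\mfg$ is a $\theta$-stable Cartan subalgebra. Let $\Lambda\subset\mft^*$ be the set of integral weights of $\mfk$, with no condition imposed on the centre of $\mfk$. Let $\Lambda^+$ be the set of dominant ones, and let $V(\la)$ be the irreducible $\mfk$-module of highest weight $\la\in\Lambda^+$.

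\subsection{Yangians and twisted Yangians}

The Yangian $Y=Y(\mfg)$ is a filtered Hopf algebra with coproduct $\Delta$, with $F_0Y=U(\mfg)$ and $\gr Y=U(\mfg[z])$. The adjoint action of $\mfg$ on $Y$ is locally finite. We use the following standard facts; see \cite[Chapter 12]{CP1}.
\begin{itemize}
\item[(Y1)] There are shift automorphisms $\tau_a$. For $y\in F_dY$, the element $\tau_a(y)$ is a polynomial in $a$ of degree at most $d$, and its coefficient of $a^d$ is obtained from the degree $d$ symbol of $y$ by setting $z=1$. The pullback of a module $V$ under $\tau_a$ is denoted $V(a)$.
\item[(Y2)] Each positive system for $(\mfg,\mfh)$ gives a triangular decomposition $Y=Y^-Y^0Y^+$ which deforms that of $U(\mfg[z])$, and $Y^0$ is commutative. The corresponding projection $\pi:Y\to Y^0$ satisfies $(\pi\ot\pi)\Delta=\Delta^0\pi$, where $\Delta^0$ is the cocommutative coproduct for which the Cartan currents are group-like.
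\item[(Y3)] For each fundamental weight $\omega_j$ there is a finite-dimensional $Y$-module $V_j$ in which $\omega_j$ has multiplicity one and all other weights are lower.
\end{itemize}

\begin{defn}
A \emph{twisted Yangian} for $(\mfg,\mfk)$ is a subalgebra $B\subset Y$ such that $\Delta(B)\subset Y\ot B$ and $\gr B=U(\mfp)$ for the induced filtration.
\end{defn}

By Theorems A and B of \cite{Lu}, such an algebra exists for every $\theta$ and is unique up to isomorphism. The algebras $Y(\mfg_N,\mathcal G)^{tw}$ of \cite{GR,GRW1,GRW2} are examples. We fix $B$ from now on, and note that $F_0B=U(\mfk)$.

\subsection{Root systems}

The nonzero weights of $\mft$ on $\mfg$ form a root system $\Phi$, possibly non-reduced, in a Euclidean space $E$ with $\mft^*=E\oplus iE$. Let $W$ be its Weyl group and $Q=\Z\Phi$. A point of $E$ is \emph{regular} if it is orthogonal to no root.

A chamber $C$ of $\Phi$ determines a positive system for $(\mfg,\mfh)$, whose simple roots are permuted by $\theta$. Let $J$ be a set of representatives for the orbits. For $j\in J$, put $\varpi_j=\omega_j|_\mft$, and let $\ga_j$ be the longest element of $\Phi$ which is a positive multiple of the restriction of the $j$-th simple root. Then the $\ga_j^\perp$ are the hyperplanes bounding $C$, and $\lan\varpi_j,\ga_k^\vee\ran=\delta_{jk}$. The group $W$ is induced by elements of the Weyl group of $\mfg$, so the $\mft$-weights of $V_j$ lie in the convex hull $\conv(W\varpi_j)$.

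Put $\wh E=E\oplus\R\delta$, with projection $x\mapsto\bar x$ to $E$. We say that $x$ lies \emph{over} $\bar x$, and we write $(x,y)=(\bar x,\bar y)$ and $|x|=|\bar x|$. The twisted loop algebra $\mfk[z^{\pm2}]\oplus z\,\mfm[z^{\pm2}]$ is graded by $\wh E$, with $\delta$ recording the power of $z$. By \cite[Chapter 8]{Kac}, it is the derived algebra of an affine Kac--Moody algebra modulo its centre, and
\[
\mfn=\mfn_\mfk^-\oplus\mfu
\]
can be taken as the positive nilpotent subalgebra. Let $R=R^+\sqcup R^-$ be the set of real roots, $\al_i$ the simple roots, and $s_i$ the simple reflections in the affine Weyl group $\wh W$. Put $\wh Q=\bigoplus_i\Z\al_i$ and $\wh Q^+=\bigoplus_i\Z_{\ge0}\al_i$. The group $\wh W$ acts linearly on $\wh E$, and on $E$ through $W$. The imaginary root spaces of $\mfn$ span the abelian subalgebra $\mfn^0=\mfu\cap\mfh[z]$.

\subsection{Walls and paths}

For $p\in E$ set
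\[
D(p)=\{\nu\in Q\,:\,|p+\nu|\le|p|\}.
\]
The hyperplanes $H_\nu=\{p:|p+\nu|=|p|\}$, where $\nu\in Q\setminus\{0\}$, will be called \emph{walls}. They are distinct and form a locally finite arrangement. A regular point $p$ is \emph{good} if no point of $\R_{>0}\,p$ lies on two walls. Good points form a dense $W$-stable set.

Along the ray through a good point, the set $D$ starts as $\{0\}$ and acquires the element $\nu$ on reaching $H_\nu$. If $r\in H_\nu$ is good, we write $r^-=(1-\eps)r$ with $\eps>0$ small, so that $D(r^-)=D(r)\setminus\{\nu\}$.

For regular $p$ and $w\in\wh W$, define the relative semi-infinite length
\[
\ell(p,w)=-\sum_{\ga\in R^+\cap w^{-1}R^-}\sgn(p,\ga).
\]
Let $S=\{\ga\in R:(p,\ga)<0\}$. Then $\ell(p,w)$ is the relative cardinality of $R^+\cap S$ and $w^{-1}R^+\cap S$, two sets with finite symmetric difference. Hence
\begin{equation}\label{cocycle}
\ell(p,vw)=\ell(p,w)+\ell(wp,v).
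\end{equation}
We also have
\begin{equation}\label{pos}
\ell(p,s_\beta)\ge1\quad\text{if }\beta\in R^+\text{ and }(p,\beta)<0.
\end{equation}
Indeed, $\ga\mapsto-s_\beta\ga$ is an involution of $R^+\cap s_\beta R^-$ whose only fixed point is $\beta$. The sum of $\ga$ and $-s_\beta\ga$ is a positive multiple of $\beta$, so at least one of them pairs negatively with $p$.

\begin{defn}\label{D:path}
A root $\beta\in R^+$ is \emph{admissible} for a regular point $p$ if $\lan p,\beta^\vee\ran\in\Z_{<0}$ and $\ell(p,s_\beta)=1$.

Let $p$ be good. A \emph{path of shape $p$} is a sequence $\eta=((c_1,\beta_1),\dots,(c_l,\beta_l))$, with $l\ge0$ and $1\ge c_1>\dots>c_l>0$, such that $\beta_s$ is admissible for $c_sp_{s-1}$ for every $s$. Here $p_0=p$ and $p_s=s_{\beta_s}p_{s-1}$. The weight of $\eta$ is
\[
\wgt(\eta)=-\sum_{s=1}^l c_s\lan p_{s-1},\beta_s^\vee\ran\,\beta_s\in\wh Q^+ .
\]
The set of paths of shape $p$ is denoted $\Pi(p)$.
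\end{defn}

These are analogues, for a real shape, of the quantum Lakshmibai--Seshadri paths and quantum alcove paths of \cite{LNSSS,FM1}. Putting $c_0=1$ and $c_{l+1}=0$, we obtain
\begin{equation}\label{hull}
p+\ol{\wgt(\eta)}=\sum_{s=0}^l(c_s-c_{s+1})\,p_s\in\conv(Wp).
\end{equation}

A \emph{tie} is a pair $(p,p')$ of distinct regular points which are the only elements of $p+Q$ of length $|p|$. The group $W$ permutes the ties. If $(p,p')$ is a tie and $\beta$ is admissible for $p$, then necessarily $s_\beta p=p'$.

\begin{lemma}\label{L:tie}
If $r\in H_\nu$ is good, then $(r,r+\nu)$ is a tie. Any tie $(p,p')$ has the following properties.
\begin{enumerate}
\item If $(p,\al_i)$ and $(p',\al_i)$ have the same sign, then $\beta$ is admissible for $p$ if and only if $s_i\beta$ is admissible for $s_ip$.
\item If $(p,\al_i)<0<(p',\al_i)$ and $\beta$ is admissible for $p$, then $\beta=\al_i$.
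\item If both $p$ and $p'$ have admissible roots, then $\lan p,\ga_j^\vee\ran\in\Z_{>0}$ for one of the roots $\ga_j$ attached to the chamber of $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first assertion we only need the regularity of $r+\nu$. If $(r+\nu,\al)=0$ with $\al\in\Phi$, then $\lan r,\al^\vee\ran$ is a nonzero integer. This forces $s_\al r=r+\nu$, which is impossible because $s_\al r$ is regular.

Let $\beta\ne\al_i$ be admissible for $p$; in the situation of (1) the condition $\beta\neq\al_i$ is automatic. Then $s_i\beta\in R^+$, and \eqref{cocycle} applied to $s_\beta=s_is_{s_i\beta}s_i$ gives
\[
1=-\sgn(p,\al_i)+\ell(s_ip,s_{s_i\beta})+\sgn(p',\al_i).
\]
This proves one implication in (1), and the other follows by symmetry. In the situation of (2) the equality contradicts \eqref{pos}.

The hypothesis of (3) is preserved by every $s_i$. If the two signs agree, this follows from (1). If they differ, then by (2) the root $\al_i$ is admissible for one of the points, so $s_i$ interchanges them. Now let $\ga\in R$ separate $p$ from $p'$, and choose $w\in\wh W$ such that $w\ga$ is simple. By (2), $w\ga$ is admissible for $wp$ or for $wp'$. Hence $s_\ga p=p'$ and $\lan p,\ga^\vee\ran\in\Z$. In particular, only one root hyperplane separates $p$ from $p'$. It must be some $\ga_j^\perp$, and we may take $\ga$ over $\ga_j$.
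\end{proof}

\subsection{Standard modules}

Fix $\xi\in E$, strictly dominant for $\mfk$, such that $(\xi,\nu)\ne0$ for all $\nu\in Q\setminus\{0\}$. For $\la,\mu\in\Lambda$, write
\[
\mu\preceq\la\quad\text{if}\quad\la-\mu\in Q\ \text{ and }\ |\re\mu+\eps\xi|\le|\re\la+\eps\xi|\ \text{ for all small }\eps>0 .
\]
Thus weights are compared by length, and $\xi$ only serves to compare weights of equal length. This is a total order on each coset of $Q$, in which every element has finitely many predecessors. All weights of $V(\mu)$ are $\preceq\mu$.

Let $\la\in\Lambda^+$. For small $\eps>0$, the points $\re\la+\eps\xi$ lie in one component of the complement of the walls and the root hyperplanes. Choose a good point $p_\la$ in this component. Then
\begin{equation}\label{Dp}
D(p_\la)=\{\nu\in Q\,:\,\la+\nu\preceq\la\}.
\end{equation}
Whenever $\la$ is under consideration, the data $J,\ga_j,\varpi_j,V_j$ refer to the chamber of $p_\la$. We set
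\[
m_j(\la)=\lfloor\lan p_\la,\ga_j^\vee\ran\rfloor\qquad(j\in J).
\]

\begin{defn}
A \emph{Drinfeld tuple} for $\la$ is a tuple $\mbP=(P_j(u))_{j\in J}$ of monic polynomials such that $P_j(u)$ has degree $m_j(\la)$ if $\theta j\ne j$, and is even of degree $2m_j(\la)$ if $\theta j=j$. The weight $\la$ is \emph{basic} if all $m_j(\la)$ vanish.
\end{defn}

Put $\la^\circ=\la-\sum_jm_j(\la)\varpi_j$. The point $\re\la^\circ+\eps\xi$ lies in the chamber of $p_\la$, and this chamber is contained in the dominant chamber of $\mfk$. Hence $\la^\circ\in\Lambda^+$, and $\la^\circ$ is basic.

Let $\mcM$ be the category of $B$-modules which are direct sums of $\mfk$-modules $V(\mu)$. It contains every finite-dimensional irreducible $B$-module. It has enough projectives, namely the modules $B\ot_{U(\mfk)}T$ with $T$ a direct sum of modules $V(\mu)$. Unless indicated otherwise, $\Ext$ is taken in $\mcM$. Let $\mcM_{\preceq\la}$ be the Serre subcategory of modules whose weights are all $\preceq\la$. It is the category of modules over
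\[
B_\la=B/B\mathfrak aB,\qquad\text{where}\quad\mathfrak a=\mathrm{Ann}_{U(\mfk)}\bigoplus_{\mu\in\Lambda^+,\ \mu\preceq\la}V(\mu).
\]
Let $e_\mu\in B_\la$ be the image of the idempotent of $U(\mfk)/\mathfrak a=\prod_\mu\End V(\mu)$ which projects onto the highest weight line of $V(\mu)$. For $X\in\mcM_{\preceq\la}$, the subspace $e_\la X$ is the weight space $X_\la$.

\begin{defn}
The \emph{standard module}, the \emph{costandard module} and the \emph{highest weight algebra} of $\la\in\Lambda^+$ are
\[
M(\la)=B_\la e_\la,\qquad N(\la)=(e_\la B_\la)^*,\qquad A(\la)=e_\la B_\la e_\la .
\]
\end{defn}

Thus $M(\la)$ is the largest quotient of $B\ot_{U(\mfk)}V(\la)$ which lies in $\mcM_{\preceq\la}$. It is not clear from the definition that $M(\la)$ is nonzero.

\section{Representations of the Iwahori subalgebra}\label{sec:Iw}

For $p\in E$, let $\msM_p$ be the quotient of $U(\mfn)$ by the left ideal generated by the weight spaces which do not lie over $D(p)$. Let $\msA_p$ be the algebra spanned by the endomorphisms of $\msM_p$ which shift weights by a multiple of $\delta$. Evaluation at the generator identifies $\msA_p$ with the sum of the weight spaces of $\msM_p$ over $0$.

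Suppose that $p$ is regular. The root vectors whose weights pair positively with $p$ annihilate the generator. By the PBW theorem, $\msA_p$ is therefore a quotient of $U(\mfn^0)$, and so it is commutative. In this section we find the character of $\msM_p$ and prove a vanishing theorem for its homology. It is convenient to work with graded duals.

\subsection{Costandard complexes}

Let $\mcC$ be the category of locally finite $\mfn$-modules $X=\bigoplus_{y\in\wh E}X_y$ such that $\mfn_\beta X_y\subset X_{y-\beta}$. Its simple objects are the one-dimensional modules $\C_y$. The injective hull $I(y)$ of $\C_y$ is the graded dual of $U(\mfn)$, with weights in $y+\wh Q^+$, and $\Hom(X,I(y))=X_y^*$. Let $\mcD$ be the bounded below derived category of $\mcC$. For $S\subset E$, let $\mcD_S$ consist of the complexes whose cohomology has all its weights over $S$.

\begin{lemma}\label{L:N}
Let $x$ lie over $S$. Up to isomorphism, there is a unique $\msN(x,S)\in\mcD_S$ with a morphism to $I(x)$ whose cone $T$ satisfies $\Hom(\C_y,T[n])=0$ for all $n$ and all $y$ over $S$. Moreover,
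\begin{equation}\label{rep}
\Hom(X,\msN(x,S))=(H^0(X)_x)^*\qquad\text{for }X\in\mcD_S .
\end{equation}
The object $\msN(x,S)$ is represented by a complex $I(x)=I^0\to I^1\to\cdots$, where for $n\ge1$ the term $I^n$ is a direct sum of modules $I(y)$ with $y$ not over $S$. All terms have weights in $x+\wh Q^+$, of finite multiplicity.
\end{lemma}

\begin{proof}
Suppose $I^0,\dots,I^n$ have been constructed. Divide the cokernel of $I^{n-1}\to I^n$ (for $n=0$, the module $I^0$) by its largest submodule with weights over $S$. The socle of the quotient has no weight over $S$, and we take $I^{n+1}$ to be the injective hull of the quotient. This gives a complex with the stated properties.

If $T$ is any cone as in the statement, its minimal injective resolution contains no $I(y)$ with $y$ over $S$. Hence $\Hom(X,T[n])=0$ for all $X\in\mcD_S$ and all $n$. This gives \eqref{rep}, and uniqueness follows.
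\end{proof}

When $S$ is the closed ball of radius $\varrho$ about $0$, we write $\mcD_\varrho$ for $\mcD_S$. If in addition $\varrho=|x|$, we write $\msN(x)$ for $\msN(x,S)$. Let $\msN_p$ be $\msN(x)$, where $\bar x=p$, with all weights shifted by $-x$. This complex depends only on $D(p)$, and $H^0(\msN_p)$ is the graded dual of $\msM_p$.

\subsection{Demazure functors}

Fix a simple root $\al_i$ and a coset of $\wh Q$ in $\wh E$. For $y$ in this coset write
\[
\lan y,\al_i^\vee\ran=n(y)+\kappa,\qquad n(y)\in\Z,\quad0\le\kappa<1 .
\]
The number $\kappa$ depends only on the coset. Let $G_\mfn$ be the pro-unipotent group of $\mfn$, and let $G_i$ be the subgroup corresponding to the positive roots other than $\al_i$. An object $X$ of $\mcC$ supported on the coset becomes a rational module over $\C^\times\ltimes G_\mfn\subset SL_2\ltimes G_i$ if $\C^\times$ acts on $X_y$ with weight $-n(y)$.

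Let $\mathsf F_iX$ be the induced $SL_2\ltimes G_i$-module, restricted to $\mfn$. It has a natural grading for which the evaluation map $\ev:\mathsf F_iX\to X$ preserves weights. We shift this grading by $-\kappa\al_i$. The derived functors of $\mathsf F_i$ are cohomology groups on $\mathbb P^1$, so they vanish above degree one and commute with filtered colimits.

The cohomology of line bundles on $\mathbb P^1$ (see \cite[II.5.2]{Ja}) gives the following lists of weights, each of multiplicity one:
\begin{equation}\label{Fsimple}
\begin{aligned}
\mathsf F_i\C_y&:\quad y-(k+\kappa)\al_i, && 0\le k\le n(y),\\
R^1\mathsf F_i\C_y&:\quad y+(k-\kappa)\al_i, && 1\le k\le-n(y)-1 .
\end{aligned}
\end{equation}

\begin{lemma}\label{L:F}
Let $X\in\mcD_\varrho$ be supported on the chosen coset, and let $y\in\wh E$ satisfy $|y|=\varrho$ and $(y,\al_i)>0$.
\begin{enumerate}
\item We have $R\mathsf F_iX\in\mcD_\varrho$, and there is a natural isomorphism $H^*(R\mathsf F_iX)_{s_iy}\cong H^*(X)_y$.
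\item If $\kappa\ne0$, then $H^*(R\mathsf F_iX)_y=0$. If $\kappa=0$, then $\ev$ induces an isomorphism $H^*(R\mathsf F_iX)_y\cong H^*(X)_y$.
\item If $y$ is in the coset, then $R\mathsf F_i\msN(y)\cong\msN(s_iy)$, and $R\mathsf F_i$ induces a bijection
\[
\Hom(X,\msN(y))\to\Hom(R\mathsf F_iX,\msN(s_iy)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The map in (1) is the action of the Weyl element of $SL_2$ followed by $\ev$. By truncation, direct limits and induction on length, it suffices to prove (1) and (2) for $X=\C_x$ with $|x|\le\varrho$. By \eqref{Fsimple}, the weights of $R\mathsf F_i\C_x$ lie on the segment from $x$ to $s_ix$. An endpoint occurs only if $(x,\al_i)\ge0$, and then only in degree zero. In that case $s_ix$ always occurs, and $x$ occurs exactly when $\kappa=0$. The other points of the segment have length less than $\varrho$, so (1) and (2) follow.

For (3), note that $I(x)$ is induced from the torus. By induction in stages, $\mathsf F_iI(x)$ is the direct sum, over $m\in|n(x)|+2\Z_{\ge0}$, of the modules induced from the irreducible $SL_2$-module of dimension $m+1$. In $\mcC$, the $m$-th summand has an injective resolution
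\[
I(x_m)\to I(x_m+(m+1)\al_i),\qquad\text{where }x_m\in x+\R\al_i\ \text{ and }\ \lan x_m,\al_i^\vee\ran=-m-\kappa .
\]
Since $|n(x)+\kappa|\le m+\kappa<m+2-\kappa$, we have $|x|\le|x_m|<|x_m+(m+1)\al_i|$. When $x=y$, equality holds only for $m=n(y)$, and then $x_m=s_iy$.

Now apply $\mathsf F_i$ to the complex of Lemma \ref{L:N}. We obtain a morphism $R\mathsf F_i\msN(y)\to I(s_iy)$ whose cone is built from modules $I(x)$ with $|x|>\varrho$. Together with (1), this identifies $R\mathsf F_i\msN(y)$ with $\msN(s_iy)$. Finally, by \eqref{rep}, a morphism $X\to\msN(y)$ amounts to a linear map $H^0(X)_y\to H^0(\msN(y))_y=\C$. The last assertion therefore follows from the naturality in (1).
\end{proof}

\subsection{Crossing a wall}

By the endomorphism algebra of $\msN(x)$ we mean $\bigoplus_{m}\Hom(\msN(x),\msN(x+m\delta))$.

\begin{prop}\label{P:wall}
Let $(p,p')$ be a tie and let $x$ lie over $p$.
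\begin{enumerate}
\item If $\beta$ is admissible for $p$, there is a morphism $\phi:\msN(x)\to\msN(s_\beta x)$ which induces an isomorphism on cohomology in all weights over $p'$. There is also an isomorphism $\sigma$ between the endomorphism algebras of the two complexes such that $\phi\circ a=\sigma(a)\circ\phi$ for all $a$.
\item If $H^*(\msN(x))$ has a weight over $p'$, then some root is admissible for $p$.
\end{enumerate}
In particular, at most one root is admissible for $p$.
\end{prop}

\begin{proof}
We prove (1) by induction on the height of $\beta$. Choose $i$ with $(\beta,\al_i)>0$. If $\beta=\al_i$, then $\msN(x)\cong R\mathsf F_i\msN(s_ix)$ and $\kappa=0$. We take $\phi=\ev$, and we let $\sigma$ be inverse to the isomorphism induced by $R\mathsf F_i$. The required properties follow from Lemma \ref{L:F} and the naturality of $\ev$.

Suppose $\beta\ne\al_i$. Since $(p',\al_i)>(p,\al_i)$, these two numbers have the same sign by Lemma \ref{L:tie}(2). Thus $s_i\beta$ is admissible for $s_ip$, and it has smaller height. One of the pairs $(x,s_\beta x)$ and $(s_ix,s_is_\beta x)$ consists of weights which pair positively with $\al_i$. By Lemma \ref{L:F}, the functor $R\mathsf F_i$ carries the two complexes of this pair to those of the other pair. It is bijective on morphisms between their shifts by multiples of $\delta$, and it identifies the cohomology over the second point. So the assertion for one pair is equivalent to the assertion for the other.

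For (2), let $y$ be a weight of $H^*(\msN(x))$ over $p'$. We use induction on the height of $y-x\in\wh Q^+$. As $(y-x,y-x)>0$, there is $i$ with $(y-x,\al_i)>0$. If $(p,\al_i)$ and $(p',\al_i)$ have the same sign, then $s_iy$ is a weight of $H^*(\msN(s_ix))$ by Lemma \ref{L:F}. The height has decreased, and we conclude by induction and Lemma \ref{L:tie}(1). Otherwise $(p,\al_i)<0<(p',\al_i)$ and $\msN(x)\cong R\mathsf F_i\msN(s_ix)$. Lemma \ref{L:F}(2) forces $\kappa=0$, so $\al_i$ is admissible for $p$.

Finally, (1) shows that $s_\beta x$ is the lowest weight of $H^*(\msN(x))$ over $p'$. This determines $\beta$.
\end{proof}

\begin{prop}\label{P:Iw}
Let $p$ be good, and let $\ga_j$ be the roots attached to its chamber.
\begin{enumerate}
\item For $n\ge1$, the homology $H_n(\mfn,\msM_p)$ has no weight over $D(p)$.
\item The algebra $\msA_p$ is polynomial, on at most $\sum_j\lfloor\lan p,\ga_j^\vee\ran\rfloor$ homogeneous generators.
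\item The set $\Pi(p)$ is finite, and $\msM_p$ is a free $\msA_p$-module with a basis of vectors of weights $\wgt(\eta)$, $\eta\in\Pi(p)$.
\end{enumerate}
\end{prop}

\begin{proof}
\textit{Step 1: the case $D(p)=\{0\}$.} By \cite{GL}, the weights of $H_n(\mfn)$ are the elements $\hat\rho-w\hat\rho$, where $w\in\wh W$ has length $n$ and $\hat\rho$ is an affine Weyl vector. Since $\hat\rho$ has positive level and $w$ preserves the invariant form, such an element is a multiple of $\delta$ only if $w=1$. Hence $\msN_p=\C_0$, and all assertions hold.

If $D(p)\ne\{0\}$, let $r$ be the last point of the segment $(0,p]$ which lies on a wall, say on $H_\nu$. Put $r'=r+\nu$. We have $D(p)=D(r)$, and rescaling the numbers $c_s$ identifies $\Pi(p)$ with $\Pi(r)$.

\textit{Step 2: proof of (1).} If no root is admissible for $r$, then $\msN_r=\msN_{r^-}$ by Proposition \ref{P:wall}(2). Suppose that $\beta$ is admissible for $r$, and put $k=-\lan r,\beta^\vee\ran$. Then $r'=s_\beta r$ is good.

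Complete $\phi$ to a triangle $X\to\msN(x)\to\msN(s_\beta x)$, where $\bar x=r$. Let $S$ be the union of $\{r\}$ and the open ball of radius $|r|$. Then $X\in\mcD_S$, and $\Hom(\C_y,\msN(s_\beta x)[n])=0$ for $y$ over $S$ by \eqref{rep}. So $X=\msN(x,S)$ by Lemma \ref{L:N}. We obtain a triangle
\[
\msN_{r^-}\to\msN_r\to\msN_{r'}\lan k\beta\ran ,
\]
where $\lan k\beta\ran$ denotes the shift of all weights by $k\beta$.

It follows that $H^n(\msN_p)_y=0$ for all good $p$, all $y\in\wh Q^+$ and all $n>0$, by induction first on the height of $y$ and then on $|D(p)|$. Thus the complex of Lemma \ref{L:N} is an injective resolution of $H^0(\msN_p)$. Its graded dual is a free resolution of $\msM_p$, and this proves (1). Moreover, the triangle dualizes to an exact sequence
\begin{equation}\label{ses}
0\to\msM_{r'}\lan k\beta\ran\xrightarrow{\ \iota\ }\msM_r\to\msM_{r^-}\to0 .
\end{equation}
By Proposition \ref{P:wall}(1), $\msA_r$ acts on the first term through an isomorphism $\msA_r\cong\msA_{r'}$.

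\textit{Step 3: proof of (2) and (3).} We use induction on $|D(p)|$. If no root is admissible for $r$, then neither the module nor the set of paths changes between $r^-$ and $r$. Let $\beta$ be admissible for $r$. According to whether a path begins with $(1,\beta)$ or not, $\Pi(r)$ is the disjoint union of $\Pi(r'^-)$, with weights shifted by $k\beta$, and $\Pi(r^-)$. The induction hypothesis applies to both $r^-$ and $r'^-$.

Suppose first that $r'$ has no admissible root. Then $\msM_{r'}=\msM_{r'^-}$ has no weight over $-\nu$, so \eqref{ses} gives $\msA_r=\msA_{r^-}$. Both outer terms of \eqref{ses} are free over this algebra, and their bases give the required basis of $\msM_r$.

Suppose now that $r'$ has an admissible root. Then there is a second injection $\iota'$, from a shift of $\msM_r$ to $\msM_{r'}$, with cokernel $\msM_{r'^-}$. The element $\zeta=\iota\iota'\in\msA_r$ has positive degree and is injective on $\msM_r$. Taking weights over $0$ in \eqref{ses}, we get $\msA_r/(\zeta)=\msA_{r^-}$. Hence $\msA_r$ is polynomial, with one more generator than $\msA_{r^-}$.

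The isomorphism $\msA_r\cong\msA_{r'}$ sends $\zeta$ to $\iota'\iota$, so it induces $\msA_{r^-}\cong\msA_{r'^-}$. Therefore
\[
0\to\msM_{r'^-}\lan k\beta\ran\to\msM_r/\zeta\msM_r\to\msM_{r^-}\to0
\]
is a sequence of free $\msA_r/(\zeta)$-modules. As $\zeta$ is injective, a homogeneous basis of the middle term lifts to a basis of $\msM_r$ over $\msA_r$.

A generator is added only in the second case. By Lemma \ref{L:tie}(3), this case occurs at no more than $\sum_j\lfloor\lan p,\ga_j^\vee\ran\rfloor$ points of $(0,p]$.
\end{proof}

\section{Deformation of standard modules}\label{sec:quant}

In this section we transfer Proposition \ref{P:Iw} first to $\mfp$ and then to $B$. We fix $\la\in\Lambda^+$ and put $p=p_\la$.

\subsection{Twisted current algebras}

Let $M^0(\la)$ be the largest quotient of $U(\mfp)\ot_{U(\mfk)}V(\la)$ whose weights are all $\preceq\la$. It is graded by the degree in $z$.

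\begin{lemma}\label{L:cl}
There is an isomorphism of $\mfn$-modules $M^0(\la)\cong\msM_p$, under which the $\mft$-weight $\la+\nu$ corresponds to the weights over $\nu$. For $n\ge1$, every $\mfk$-type $V(\mu)$ of $H_n(\mfu,M^0(\la))$ satisfies $\mu\succ\la$.
\end{lemma}

\begin{proof}
As an $\mfn$-module, $U(\mfp)\ot_{U(\mfk)}V(\la)$ is the quotient of $U(\mfn)$ by relations of $\mft$-weights $s_\al\la-\al$, one for each simple root $\al$ of $\mfk$. These weights are $\succ\la$. By \eqref{Dp}, $\msM_p$ is therefore the quotient of this module by the $\mfn$-submodule $K$ generated by the weights $\succ\la$.

The submodule $K$ contains the $\mfk$-highest vectors of weights $\mu\succ\la$. Since $\mfn_\mfk^-\subset\mfn$, it contains the corresponding isotypic components. These components include all vectors of weight $\succ\la$, so they generate $K$ over $U(\mfu)$. Hence $K$ is a $\mfp$-submodule, which proves the first assertion.

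By Kostant's theorem \cite{Ko}, the only dominant weight of $H_*(\mfn_\mfk^-,V(\mu))$ is $\mu$, and it occurs in degree zero. The Hochschild--Serre spectral sequence thus identifies $\Hom_\mfk(V(\mu),H_n(\mfu,M^0(\la)))$ with the $\mu$-weight space of $H_n(\mfn,M^0(\la))$. Now apply Proposition \ref{P:Iw}(1).
\end{proof}

\subsection{Flatness}

Filter $M(\la)$ by the subspaces $F_dB\cdot e_\la$, and give $A(\la)=M(\la)_\la$ the induced filtration. Define
\begin{equation}\label{chi}
\chi_\la=\sum_{\eta\in\Pi(p_\la)}e^{\la+\ol{\wgt(\eta)}} .
\end{equation}

\begin{prop}\label{P:flat}
We have $\gr M(\la)\cong M^0(\la)$ and $\gr A(\la)\cong\msA_p$. The right $A(\la)$-module $M(\la)$ has a basis of weight vectors with character $\chi_\la$. For $X\in\mcM_{\preceq\la}$ and $n\ge1$,
\begin{equation}\label{ext}
\begin{aligned}
\Hom(M(\la),X)&=X_\la, &\qquad \Ext^n(M(\la),X)&=0,\\
\Hom(X,N(\la))&=X_\la^*, & \Ext^n(X,N(\la))&=0 .
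\end{aligned}
\end{equation}
For dominant $\mu\preceq\la$, the left $A(\la)$-module $e_\la B_\la e_\mu$ is free, and its rank is the multiplicity of $\ch V(\mu)$ in $\chi_\la$.
\end{prop}

\begin{proof}
Put $T_n=H_n(\mfu,M^0(\la))$. This is a graded $\mfk$-module, and $T_0=V(\la)$. Let $\mathcal P_n=B\ot_{U(\mfk)}T_n$, with its natural filtration. By the PBW theorem, $\gr\mathcal P_n=U(\mfp)\ot_{U(\mfk)}T_n$. These are the terms of the minimal graded projective resolution of $M^0(\la)$, whose differentials we denote by $d_n$. All filtrations are exhaustive, bounded below and $\mfk$-stable. Since $\mfk$ acts semisimply, taking isotypic components commutes with $\gr$.

Lift $d_1|_{T_1}$ to a filtered $\mfk$-homomorphism, and extend it to a $B$-homomorphism $\wt d_1:\mathcal P_1\to\mathcal P_0$. Let $\mu\succ\la$. As $V(\mu)$ does not occur in $M^0(\la)$, the map $d_1$ is surjective on $\mu$-isotypic components. Hence, on these components, $\wt d_1$ maps $F_d\mathcal P_1$ onto $F_d\mathcal P_0$ for every $d$.

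Now let $f:T_2\to\mathcal P_1$ be a filtered $\mfk$-homomorphism lifting $d_2|_{T_2}$. Then $\wt d_1f$ lowers the filtration degree. By Lemma \ref{L:cl}, all types of $T_2$ are $\succ\la$. So there is a $\mfk$-homomorphism $g:T_2\to\mathcal P_1$ which lowers the filtration degree and satisfies $\wt d_1g=\wt d_1f$. The map $f-g$ extends to a lift $\wt d_2$ of $d_2$ with $\wt d_1\wt d_2=0$.

It follows that $\gr\ker\wt d_1=\ker d_1$. Consequently $\wt d_1$ is strict, and its cokernel has associated graded module $M^0(\la)$. This cokernel lies in $\mcM_{\preceq\la}$, while the image of $\wt d_1$ is generated by types $\succ\la$. The cokernel is therefore $M(\la)$. Passing to the weight $\la$ gives $\gr A(\la)\cong\msA_p$, and the basis in Proposition \ref{P:Iw}(3) lifts to a basis of $M(\la)$.

The map $\wt d_2:\mathcal P_2\to\ker\wt d_1$ is surjective on associated graded modules. It is thus surjective, and $\gr\ker\wt d_2=\ker d_2$. We can then lift $d_3$ to a map $\mathcal P_3\to\ker\wt d_2$, and so on. This gives a projective resolution $\mathcal P_\bullet$ of $M(\la)$. For $n\ge1$ we have $\Hom(\mathcal P_n,X)=\Hom_\mfk(T_n,X)=0$, which proves the first line of \eqref{ext}.

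So far we have used only the filtration of $B$ and the adjoint action of $\mfk$. There is an anti-automorphism of $\mfg$ which fixes $\mfh$ and commutes with $\theta$. Indeed, $\theta=\Ad(s)\theta_0$, where $\theta_0$ is a diagram automorphism, $s\in\exp\mft$ and $\Ad(s)^2=1$, so the transposition of the Chevalley generators has this property. It identifies $\gr B^{\mathrm{op}}$ with $U(\mfp)$, and everything above applies to the right module $e_\la B_\la$. The multiplicity spaces of $\mfk$ in $M^0(\la)$ are graded summands of a free $\msA_p$-module, so they are free. This proves the assertion about $e_\la B_\la e_\mu$.

Finally, take the resolution of $e_\la B_\la$ by right modules $T_n'\ot_{U(\mfk)}B$, and replace each term by the direct sum of the duals of its isotypic components. The $n$-th term then represents the exact functor $X\mapsto(T_n'\ot_{U(\mfk)}X)^*$ on $\mcM$, so we obtain an injective resolution of $N(\la)$. For $n\ge1$ this functor vanishes on $\mcM_{\preceq\la}$. This proves the second line of \eqref{ext}.
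\end{proof}

If $\la$ is basic, then $A(\la)=\C$ by Proposition \ref{P:Iw}(2). In this case $M(\la)$ is nonzero and finite-dimensional.

\subsection{Highest weight algebras}

Let $j_1,\dots,j_m$ be a list in which each $j\in J$ occurs $m_j(\la)$ times. Let $\Gamma$ be the group of transformations of $\C[a]=\C[a_1,\dots,a_m]$ generated by the transpositions $a_s\leftrightarrow a_t$ with $j_s=j_t$, and by the sign changes $a_s\mapsto-a_s$ with $\theta j_s=j_s$. Consider the $B\ot\C[a]$-module
\begin{equation}\label{tensor}
V_{j_1}(a_1)\ot\cdots\ot V_{j_m}(a_m)\ot M(\la^\circ).
\end{equation}

\begin{prop}\label{P:A}
The module \eqref{tensor} lies in $\mcM_{\preceq\la}$, and its $\la$-weight space is free of rank one over $\C[a]$. After replacing each $V_j$ by a shift which depends only on $j$ and on the chamber of $p$, the action on this weight space defines an isomorphism $\varphi:A(\la)\to\C[a]^\Gamma$.
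\end{prop}

\begin{proof}
\textit{Step 1: weights.} Put $q=\re\la^\circ+\eps\xi$ with $\eps>0$ small. If $\la^\circ+\nu$ is a weight of $M(\la^\circ)$, then $q+\nu\in\conv(Wq)$. This follows from Proposition \ref{P:flat} and \eqref{hull}, by letting $p_{\la^\circ}$ tend to $q$. The points $q$ and $\varpi_j$ lie in the same closed chamber. Hence every weight $\mu$ of \eqref{tensor} satisfies
\[
\re\mu+\eps\xi\in\conv(Wq)+\sum_s\conv(W\varpi_{j_s})=\conv\big(W(\re\la+\eps\xi)\big),
\]
and so $\mu\preceq\la$.

Call a vector a \emph{top vector} if it spans a weight space and the real parts of all other weights have smaller pairing with $p$. Each factor of \eqref{tensor} has a top vector, of weight $\varpi_{j_s}$ or $\la^\circ$. Their product spans the $\la$-weight space. This defines a homomorphism $\varphi:A(\la)\to\C[a]$.

\textit{Step 2: the associated graded map.} By (Y1), $\varphi$ is filtered if $\deg a_s=1$, and $\gr\varphi$ sends the class of $hz^d\in\mfn^0$ to $\sum_s\omega_{j_s}(h)\,a_s^d$. Here $h$ is any element of $\mfh$ with $\theta h=(-1)^dh$. We obtain the even power sums in each group of variables, and also the odd power sums in the groups with $\theta j\ne j$. Thus the image of $\gr\varphi$ is $\C[a]^\Gamma$, which has Krull dimension $m$. By Proposition \ref{P:Iw}(2), $\gr\varphi$ is injective. It remains to make the image of $\varphi$ invariant under $\Gamma$.

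\textit{Step 3: permutations.} Let $B[\nu]$ be the weight spaces of $B$ under $\mft$, and put $K=\sum_{(\nu,p)>0}B[-\nu]\,B[\nu]$. Modulo $K$, the algebra $B[0]$ is spanned by ordered monomials in lifts of a basis of $\mft\oplus\mfn^0$. The projection $\pi$ of (Y2) annihilates $K$ and sends these monomials to elements with linearly independent symbols. So $\pi$ identifies $\ol B=B[0]/K$ with a subalgebra of $Y^0$.

The coideal property gives $\Delta^0(\ol B)\subset Y^0\ot\ol B$. As $\Delta^0$ is cocommutative, $\ol B$ is a cocommutative bialgebra. The algebra $B[0]$ acts on any top vector through a character of $\ol B$. By (Y2), the character of the top vector of \eqref{tensor} is the convolution of the characters of the factors, and this does not depend on their order. Since $B[0]$ maps onto $A(\la)$, the image of $\varphi$ is invariant under the transpositions in $\Gamma$.

\textit{Step 4: sign changes.} Let $\theta j=j$. Apply Steps 1 and 2 with $\la$ replaced by $\varpi_j$, and $\xi$ by a generic point of the chamber of $p$. The module \eqref{tensor} becomes $V_j(a)$, because $M(0)$ is the trivial module. Thus the values of the top character of $V_j(a)$ on $\ol B$ form a subalgebra of $\C[a]$ whose associated graded algebra is $\C[a^2]$. It is generated by a quadratic polynomial, so after a shift of $V_j$ it equals $\C[a^2]$. Then $V_j(a)$ and $V_j(-a)$ give the same character of $\ol B$. By Step 3, the image of $\varphi$ is invariant under $\Gamma$.
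\end{proof}

The characters of $A(\la)$ now correspond to the Drinfeld tuples for $\la$. The $\Gamma$-orbit of $(a_1,\dots,a_m)$ is sent to
\[
P_j(u)=\prod_{s:\,j_s=j}(u-a_s)\quad\text{if }\theta j\ne j,\qquad
P_j(u)=\prod_{s:\,j_s=j}(u^2-a_s^2)\quad\text{if }\theta j=j .
\]
We write $\C_\mbP$ for the one-dimensional $A(\la)$-module attached to $\mbP$.

\section{Characters and reciprocity}\label{sec:main}

We can now prove the main results. Throughout, $B$ is a twisted Yangian for an arbitrary symmetric pair $(\mfg,\mfk)$ with $\mfg$ simple.

\subsection{The character formula}

For a Drinfeld tuple $\mbP$ for $\la$, put $M(\la,\mbP)=M(\la)\ot_{A(\la)}\C_\mbP$.

\begin{thrm}\label{T:char}
Let $\la\in\Lambda^+$.
\begin{enumerate}
\item The algebra $A(\la)$ is polynomial in $\sum_jm_j(\la)$ variables, and $M(\la)$ is a free $A(\la)$-module of rank $|\Pi(p_\la)|$.
\item The module $M(\la,\mbP)$ is universal among the modules in $\mcM_{\preceq\la}$ which are generated by a vector of weight $\la$ on which $A(\la)$ acts by $\mbP$.
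\item For every Drinfeld tuple $\mbP$,
\[
\ch M(\la,\mbP)=\sum_{\eta\in\Pi(p_\la)}e^{\la+\ol{\wgt(\eta)}} .
\]
In particular, the dimension of $M(\la,\mbP)$ and its decomposition under $\mfk$ do not depend on $\mbP$.
\end{enumerate}
\end{thrm}

\begin{proof}
Parts (1) and (3) follow from Propositions \ref{P:flat} and \ref{P:A}. Part (2) follows from the equality $\Hom(M(\la),X)=X_\la$ in \eqref{ext}.
\end{proof}

\begin{crl}\label{C:irr}
Each $M(\la,\mbP)$ has a unique irreducible quotient $L(\la,\mbP)$. These modules are pairwise non-isomorphic and exhaust the finite-dimensional irreducible $B$-modules. Moreover, $L(\la,\mbP)$ is a subquotient of the module \eqref{tensor}, specialized at any point corresponding to $\mbP$.
\end{crl}

\begin{proof}
The module $M(\la,\mbP)$ is generated by its one-dimensional $\la$-weight space, so it has a unique maximal submodule. Let $L$ be finite-dimensional and irreducible. Its weights lie in one coset of $Q$, and the largest of them, say $\la$, is dominant. The space $L_\la=e_\la L$ is an irreducible $A(\la)$-module, so it is isomorphic to a unique $\C_\mbP$. Now apply Theorem \ref{T:char}(2), first to $L$ and then to the submodule of the specialization of \eqref{tensor} generated by its top vector.
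\end{proof}

\begin{rmk}\label{R:ex}
We give some examples.
\begin{enumerate}
\item Suppose that $\la$ is the smallest dominant weight in $\la+Q$. Then $M(\la,\mbP)$ has the single $\mfk$-type $V(\la)$, with multiplicity one, so $V(\la)$ extends to a $B$-module. For the pair $(\mfso_N,\mfso_{N-2l}\oplus\mfso_{2l})$, either half-spin weight of $\mfso_{2l}$ has this property for a suitable $\xi$. This constructs the spinor modules; compare the difficulty described at the end of the introduction of \cite{GRW2}.

\item Suppose that $\mfk$ is semisimple, with Weyl group $W_\mfk$, and let $P=\sum_j\Z\varpi_j$. A basic weight is determined by its class modulo $P$ and by the chamber of $p_\la$, which can be any chamber inside the dominant chamber of $\mfk$. Hence there are $[\Lambda:P]\,[W:W_\mfk]$ basic weights. For the pair $(E_8,\mfso_{16})$ this number is $270$.

\item For the pair $(G_2,\mfsl_2\oplus\mfsl_2)$, write weights as $(a,b)$, where $a$ refers to the short root of $\mfk$. The basic weights outside the weight lattice of $G_2$ are $(1,0)$, $(0,1)$ and $(2,1)$. The first two give modules of dimension $2$. For the third there are eight paths, and $M(2,1)\cong V(2,1)\oplus V(1,0)$ as a $\mfk$-module.
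\end{enumerate}
\end{rmk}

\subsection{BGG reciprocity}

The next theorem, together with Theorem \ref{T:char}(1), says that $\mcM_{\preceq\la}$ is an ungraded counterpart of the affine highest weight categories of \cite{Kl}.

\begin{thrm}\label{T:BGG}
Let $\la,\mu\in\Lambda^+$.
\begin{enumerate}
\item We have $\Ext^n(M(\la),N(\mu))=0$ unless $n=0$ and $\la=\mu$.
\item For $\mu\preceq\la$, the projective object $B_\la e_\mu$ of $\mcM_{\preceq\la}$ has a finite filtration by standard modules $M(\nu)$ with $\mu\preceq\nu\preceq\la$. The number of factors equal to $M(\nu)$ is
\[
(B_\la e_\mu:M(\nu))=[M(\nu,\mbP):V(\mu)],
\]
for any Drinfeld tuple $\mbP$ for $\nu$.
\item For $X,X'\in\mcM_{\preceq\la}$, we have $\Ext^*_{B_\la}(X,X')=\Ext^*(X,X')$.
\end{enumerate}
\end{thrm}

\begin{proof}
If $\la-\mu\notin Q$, then (1) is clear. Otherwise apply the first line of \eqref{ext} if $\mu\preceq\la$, and the second line, for the weight $\mu$, if $\la\prec\mu$.

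We prove (2) by induction on $\la$. Let $K=B_\la e_\la B_\la e_\mu$. The quotient $B_\la e_\mu/K$ is zero if $\mu=\la$. Otherwise it equals $B_{\la'}e_\mu$, where $\la'$ is the dominant weight preceding $\la$, and so it has the required filtration. Multiplication gives a surjection
\[
M(\la)\ot_{A(\la)}e_\la B_\la e_\mu\to K .
\]
By Proposition \ref{P:flat}, the source is a direct sum of $[M(\la,\mbP):V(\mu)]$ copies of $M(\la)$. It remains to show that the kernel $Z$ vanishes.

The surjection is bijective in weight $\la$. If $Z\ne0$, its largest weight $\nu$ therefore satisfies $\nu\prec\la$, and $\Hom(Z,N(\nu))\ne0$ by \eqref{ext}. By (1), this space embeds in the middle term of the exact sequence
\[
\Ext^1(B_\la e_\mu,N(\nu))\to\Ext^1(K,N(\nu))\to\Ext^2(B_\la e_\mu/K,N(\nu)).
\]
The first term vanishes because $B_\la e_\mu$ is projective in the Serre subcategory $\mcM_{\preceq\la}$. The last term vanishes by (1) and induction. This contradiction proves (2).

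The same argument applies to right modules, so each $(e_\mu B_\la)^*$ has a finite filtration by costandard modules. Any $X'\in\mcM_{\preceq\la}$ has a right resolution by products of the modules $(e_\mu B_\la)^*$. By (1) and (2), these products are acyclic for $\Ext^*(B_\la e_\nu,-)$. As $\Hom(B_\la e_\nu,-)$ is exact on $\mcM_{\preceq\la}$, we get $\Ext^n(B_\la e_\nu,X')=0$ for $n\ge1$. Hence a projective resolution of $X$ over $B_\la$ computes $\Ext^*(X,X')$, which proves (3).
\end{proof}

\begin{crl}\label{C:Euler}
Let $X\in\mcM$ be finite-dimensional. Then $\bigoplus_{\nu,n}\Ext^n(M(\nu),X)$ is finite-dimensional, and
\[
\ch X=\sum_{\nu\in\Lambda^+}\ \sum_{n\ge0}(-1)^n\dim\Ext^n(M(\nu),X)\cdot\chi_\nu ,
\]
where $\chi_\nu$ is given by \eqref{chi}.
\end{crl}

\begin{proof}
Put $N(\mu,\mbP)=(\C_\mbP\ot_{A(\mu)}e_\mu B_\mu)^*$. By the version of Proposition \ref{P:flat} for right modules, it has character $\chi_\mu$, and the Koszul complex of $\C_\mbP$ gives it a finite right resolution by direct sums of copies of $N(\mu)$. By Theorem \ref{T:BGG}(1), $\Ext^*(M(\nu),N(\mu,\mbP))$ vanishes for $\nu\ne\mu$. By \eqref{ext}, it is $\C$ in degree zero for $\nu=\mu$. So the corollary holds for $N(\mu,\mbP)$.

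If the corollary holds for two terms of a short exact sequence, it holds for the third. The module $N(\mu,\mbP)$ has one composition factor $L(\mu,\mbP)$, and all weights of its other factors are $\prec\mu$. By induction on $\mu$, the corollary holds for every $L(\mu,\mbP)$, and hence for every $X$.
\end{proof}

\end{document}
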